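\documentclass[a4paper,12pt]{amsart}
\usepackage{amsmath,amssymb,mathrsfs}
\numberwithin{equation}{subsection}
\theoremstyle{plain}
\newtheorem*{thm*}{Theorem}
\newtheorem*{lem*}{Lemma}
\newtheorem*{prop*}{Proposition}
\newtheorem*{cor*}{Corollary}
\theoremstyle{remark}
\newtheorem*{rem*}{Remarks}
\renewcommand{\theenumi}{\alph{enumi}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\newcommand{\ol}{\overline}
\newcommand{\CB}{\mathscr B}
\newcommand{\g}{\gamma}
\newcommand{\D}{\Delta}
\DeclareMathOperator{\cone}{cone}

\begin{document}

\title{Root systems, heights and the completion of weak order}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The weak order of a Coxeter group is a complete meet semilattice with the join orthogonality property, but it is a lattice only if the group is finite. Dyer conjectured that the biclosed sets of positive roots, among which the weak order sits as an order ideal, always form a complete ortholattice, with joins given by closures of unions. This has been proved for affine groups, and the lattice property is also known in rank three. We prove the conjecture, in arbitrary rank, whenever the product of any two distinct simple generators has order $2$, $3$ or $\infty$. This covers all simply laced, right-angled and universal Coxeter groups. For the same groups, we prove Dyer's conjecture that maximal chains of biclosed sets come from reflection orders. The main step is a convexity theorem for the roots of bounded height in a root system of rank three.
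\end{abstract}

\maketitle

\section*{Introduction}

\subsection*{Introduction to the problem}
Let $(W,S)$ be a Coxeter system with root system $\Phi$ and positive roots $\Phi_+$. An element $w$ of $W$ is determined by the finite set $\Phi_w:=\Phi_+\cap w(-\Phi_+)$, and inclusion of these sets defines the weak order. Dyer's theory of rootoids \cite{DyGrp1} starts from two properties of this order. Every non-empty family has a meet. Also, if each $\Phi_{x_i}$ is disjoint from $\Phi_y$ and the $x_i$ have a join $x$, then $\Phi_x$ is disjoint from $\Phi_y$; this is the join orthogonality property (JOP). By \cite[Theorem 6.7]{DyGrp1}, every Coxeter system has both properties, and so gives a principal rootoid, but all joins exist only when $W$ is finite.

There is a natural candidate for the missing joins. A subset of $\Phi_+$ is \emph{closed} if it contains each root which is a non-negative combination of two of its elements. It is \emph{coclosed} if its complement in $\Phi_+$ is closed, and \emph{biclosed} if it is both. The finite biclosed sets are the sets $\Phi_w$. For example, the positive roots of the infinite dihedral group are linearly ordered by slope, with a simple root at each end, and the biclosed sets are the initial and final segments of this order. The two simple generators have no upper bound in $W$, but they have the join $\Phi_+$ among biclosed sets.

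Let $\CB$ be the set of biclosed sets, ordered by inclusion. Dyer conjectured that $\CB$ is always a complete ortholattice, in which the join of a family is the closure of its union, and that its maximal chains come from reflection orders \cite[Section 2]{DyWeak}. The lattice conjecture is the motivation given in \cite{DyGrp1} for introducing rootoids. Our main result is the following.

\begin{thm*}
Let $(W,S)$ be a Coxeter system, of finite or infinite rank, in which $rs$ has order $2$, $3$ or $\infty$ for all distinct $r,s\in S$.
\begin{enumerate}
\item The closure of any coclosed subset of $\Phi_+$ is biclosed.
\item $\CB$ is a complete ortholattice, and the weak order of $W$ is an order ideal of it. The join of any family in $\CB$ is the closure of its union, and the JOP holds for all families in $\CB$.
\item Every maximal chain of $\CB$ is the set of initial sections of a unique reflection order. In particular, the biclosed sets are exactly the initial sections of reflection orders.
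\end{enumerate}
\end{thm*}

For these groups, (b) extends \cite[Theorem 6.7]{DyGrp1} from bounded families of finite biclosed sets to arbitrary families of arbitrary biclosed sets. The groups in question are the Weyl groups of symmetric generalized Cartan matrices. They include the groups $E_n$ for all $n$, all right-angled Coxeter groups and the universal Coxeter groups of all ranks. The conjectures for Coxeter groups with other finite labels are not settled here.

The earlier results are as follows. Dyer proved the closure formula for joins which exist in $W$ \cite[Theorem 1.5]{DyWeak}. The lattice property was proved by Wang for affine groups of rank three \cite{Wang}. Barkley and Speyer proved it in types $\widetilde A$ and $\widetilde C$ \cite{BS1}, and then, with the closure formula, in all affine types \cite{BS2}. They also prove (c) for affine groups, where they credit it to unpublished work of Dyer. Barkley, Defant, Hersh, McCammond, McConville and Speyer treated the universal group of rank three \cite{BDH1}, and recently proved the lattice property and (c) for all groups of rank three \cite{BDH2}. We know of no earlier proof of the lattice property for any irreducible group of rank at least four which is neither finite nor affine. A different formula for joins, in terms of Bruhat paths, holds for bounded families and fails in general \cite{GPX}; it plays no role here.

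Our strategy is the one proposed in \cite{BS2}. Barkley and Speyer call an ordering of $\Phi_+$ \emph{suitable} if, in each finite initial section of each rank three subsystem, every biclosed set is cut out by a hyperplane. They show that a suitable ordering implies Dyer's conjectures, construct one in the finite crystallographic and untwisted affine cases, and conjecture that one always exists. We prove that for a symmetric generalized Cartan matrix, the ordering by any generic height function is suitable. The separation theorem of \cite{BDH2} concerns biclosed subsets of the whole of $\Phi_+$, so it does not apply until one knows that a biclosed subset of an initial section can be extended. We do not use it.

\subsection*{Introduction to this paper}
Section \ref{s1} recalls facts about root systems, and Section \ref{s2} proves some inequalities for heights of roots.

Section \ref{s3} contains the new step. Suppose that, in rank three, a root $\g$ lies in the cone spanned by those roots of smaller absolute height which are on one side of a plane. We show that two of these roots already suffice. Otherwise, we move from $\g$ to a facet of the cone, within the plane of a suitable rank two parabolic subsystem through $\g$. One of the two simple roots of the plane of that facet turns out to be both lower and higher than $\g$.

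Section \ref{s4} deduces part (a) of the theorem, and Section \ref{s5} deduces (b) and (c). The method of these two sections, extension of a biclosed set by one root at a time, is due to Barkley and Speyer \cite{BS2}. We give the arguments in full, in the form needed here.

\section{Background, notation and conventions}\label{s1}

\subsection{Root systems}\label{ss1.1}
Throughout, $(W,S)$ is as in the theorem. Let $V$ be a real vector space with basis $\Pi=\{\alpha_s\mid s\in S\}$. Give it a symmetric bilinear form such that $\ip{\alpha_s}{\alpha_s}=2$, and such that $\ip{\alpha_r}{\alpha_s}$ is $0$, $-1$ or an integer $\leq -2$ according as $rs$ has order $2$, $3$ or $\infty$. Always choosing $-2$ in the last case gives the standard root system. We allow the other choices since they occur in subsystems.

The group $W$ acts on $V$, the roots are the elements of $\Phi:=W\Pi$, and the reflection in a root $x$ is $s_x(y)=y-\ip xy x$. Every root is an integral combination of $\Pi$ with coefficients all of one sign, and each element of $W$ makes only finitely many positive roots negative (see \cite[Ch.~4]{BjBr}, \cite{Kac}). Inner products of roots are integers. The rank of $\Phi$ is $|\Pi|$.

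We write $\cone(A)$ for the set of non-negative linear combinations of $A\subseteq V$. A vector is \emph{between} $x$ and $y$ if it equals $\lambda x+\mu y$ with $\lambda,\mu>0$.

\subsection{Closed sets}\label{ss1.2}
Let $Y\subseteq\Phi_+$. A subset $A$ of $Y$ is \emph{closed in} $Y$ if it contains every element of $Y$ which is between two elements of $A$. It is \emph{coclosed in} $Y$ if $Y\setminus A$ is closed in $Y$, and \emph{biclosed in} $Y$ if both conditions hold. We omit ``in $Y$'' when $Y=\Phi_+$. The closure $\ol A$ is the smallest closed set containing $A$. Unions of coclosed sets are coclosed.

If $X=-X\subseteq\Phi$, a \emph{half} of $X$ is a subset $H$ such that $X$ is the disjoint union of $H$ and $-H$. It is \emph{separable} if some linear form is positive on $H$. It is \emph{coherent} if there is no relation $\lambda x+\mu y+\nu z=0$ with $x,y,z\in H$ and $\lambda,\mu,\nu>0$. Such a relation must involve both a positive and a negative root. Hence $H$ is coherent if and only if $H\cap\Phi_+$ is biclosed in $X\cap\Phi_+$.

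\subsection{Subsystems}\label{ss1.3}
We use the following theorem of Deodhar \cite{Deo} and Dyer \cite{DyRef}. Let $W'$ be generated by the reflections in a set $Y$ of roots, and put $\Psi:=W'Y$. Then there is $\Pi'\subseteq\Psi\cap\Phi_+$ with $|\Pi'|\leq|Y|$ such that distinct elements of $\Pi'$ have non-positive inner product, the reflections in $\Pi'$ are Coxeter generators of $W'$, $\Psi=W'\Pi'$, and $\Psi\cap\Phi_+\subseteq\cone(\Pi')$.

If $Y$ is finite and linearly independent, then $\Pi'$ is a basis of the span of $Y$. So $\Psi$ is a root system as in \ref{ss1.1}, of rank $|Y|$. Similarly, if $P$ is a plane spanned by roots, then $\Phi\cap P$ is a root system of rank two. Indeed, of three positive roots in $P$, one is between the other two, and it has positive inner product with one of them.

\subsection{Frames}\label{ss1.4}
A \emph{frame} is a set $\D=w\Pi$ with $w\in W$. Any frame may serve as the set of simple roots in \ref{ss1.1} and \ref{ss1.3}, and every root belongs to a frame. The roots in $\cone(\D)$ are called \emph{$\D$-positive}. Since $\ip bb>0$, a $\D$-positive root $b$ has positive inner product with some element of $\D$.

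For $x\in\D$, the $s_x\D$-positive roots are obtained from the $\D$-positive roots by replacing $x$ by $-x$. Passing from $\D$ to $s_x\D$ decreases the sum of the coordinates of a vector $b$ by $\ip bx$.

\subsection{Dihedral sequences}\label{ss1.5}
Let $x,y$ be linearly independent roots with $\ip xy=-n\leq-2$. The \emph{sequence of $(x,y)$} is defined by
\[
x_{-1}=-y,\qquad x_0=x,\qquad x_{i+1}=nx_i-x_{i-1}=-s_{x_i}(x_{i-1}).
\]
Its terms are roots. For $i\geq0$ one has $x_i=p_{i+1}x+p_iy$, where $p_0=0$, $p_1=1$ and $p_{i+1}=np_i-p_{i-1}$. The integers $p_i$ increase strictly, and $x_{i+1}$ is between $x_i$ and $y$ for $i\geq 0$.

\section{Heights}\label{s2}

\subsection{Height functions}\label{ss2.1}
From here until \ref{ss4.5}, $\Phi$ has finite rank. Fix a \emph{height function}, that is, a linear form $h$ on $V$ which is positive on $\Pi$ and injective on $\Phi$. It suffices to take positive values on $\Pi$ which are linearly independent over $\mathbb Q$. Only finitely many roots have height in a given bounded interval. The restriction of $h$ to a subsystem as in \ref{ss1.3} is again a height function.

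An \emph{inversion} of a frame $\D$ is a $\D$-positive root of negative height. Each frame has finitely many inversions, and each frame other than $\Pi$ contains one of its inversions. For $\g\in\Phi_+$, put
\[
X_\g:=\{x\in\Phi\mid |h(x)|<h(\g)\}.
\]

\subsection{}\label{ss2.2}
The following inequalities involve only two roots.

\begin{lem*}
\leavevmode
\begin{enumerate}
\item Let $x,y$ be $\D$-positive roots for some frame $\D$. If $\ip xy=-n\leq-2$ and $h(x)<0$, then $h(y)>(n-1)|h(x)|$.
\item If $x,\g$ are roots with $0<h(x)<h(\g)$ and $\ip x\g>0$, then $s_x\g\in X_\g$.
\end{enumerate}
\end{lem*}

\begin{proof}
If (a) fails, the sequence of $(x,y)$ satisfies $h(x_1)\leq h(x_0)<0$. By the recursion, $h(x_{i+1})\leq h(x_i)<0$ for all $i\geq0$. So $\D$ has infinitely many inversions, which is impossible.

For (b), let $k:=\ip x\g$. Then $h(s_x\g)=h(\g)-kh(x)<h(\g)$. Suppose that $h(s_x\g)\leq-h(\g)$, so that $k\geq3$. Define roots $z_i$ for $i\in\mathbb Z$ by $z_0=x$, $z_1=\g$ and $z_{i+1}+z_{i-1}=kz_i$. Then $z_{-1}=-s_x\g$, so both $z_1$ and $z_{-1}$ are higher than $z_0$. By the recursion, the heights increase strictly in both directions from $z_0$, and all $z_i$ are positive. But $s_xz_i=-z_{-i}$, so $s_x$ makes infinitely many positive roots negative, a contradiction.
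\end{proof}

\subsection{A lower bound for heights}\label{ss2.3}
For the rest of this section, $\Phi$ has rank three. For a frame $\{e,f,g\}$, we write
\[
n:=-\ip ef,\qquad n':=-\ip eg,\qquad n'':=-\ip fg,\qquad \eta:=-h(e).
\]
If $b=b_ee+b_ff+b_gg$, then
\begin{equation}\label{eq2.3.1}
\begin{aligned}
\ip be&=2b_e-nb_f-n'b_g,\\
\ip bf&=2b_f-nb_e-n''b_g,\\
\ip bg&=2b_g-n'b_e-n''b_f.
\end{aligned}
\end{equation}

\begin{lem*}
Let $\D=\{e,f,g\}$ be a frame with $n\geq1$, $h(f)>\eta>0$ and $h(g)>0$. Let $b$ be a $\D$-positive root with $b_f\geq1$ and $\ip be\leq0$. If $n'=1$, assume also that $h(e+g)>0$ or $\ip b{e+g}\leq0$. Then $h(b)\geq h(f)$.
\end{lem*}

\begin{proof}
One has $h(b)=b_fh(f)-b_e\eta+b_gh(g)$, so the conclusion holds if $b_f>b_e$. By \eqref{eq2.3.1}, this is so when $n\geq2$ and $\ip bf>0$.

Suppose first that $n'\geq2$. Then $h(g)>(n'-1)\eta\geq\eta$ by Lemma \ref{ss2.2}(a), so the conclusion also holds if $b_g\geq b_e$. This is so when $\ip bg>0$. We may therefore assume that $\ip bf>0$ and $n=1$. From $2b_e\leq b_f+n'b_g$ we get $b_e\eta\leq\frac12b_fh(f)+b_gh(g)$, and hence $h(b)\geq\frac12b_fh(f)$. This suffices if $b_f\geq2$. If $b_f=1$, then $\ip bf>0$ gives $b_e\leq1$. Either $b_e=0<b_f$, or $b_e=1$ and $\ip be\leq0$ forces $b_g\geq1=b_e$.

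Now suppose that $n'\leq1$. We first reduce to the case $\ip bg\leq0$. Suppose $k:=\ip bg>0$. The root $b':=s_gb$ is lower than $b$, has the same coordinate $b_f$, and satisfies $\ip{b'}g<0$. If $\ip{b'}e\leq0$, replace $b$ by $b'$. Otherwise $n'=1$ and $k':=\ip{b'}e=\ip b{e+g}$ satisfies $0<k'\leq k$, so $h(e+g)>0$ by hypothesis. Then
\[
b'':=s_eb'=b-k'(e+g)-(k-k')g
\]
is lower than $b$, with $\ip{b''}e<0$ and $\ip{b''}g=\ip be\leq0$. Replace $b$ by $b''$.

So assume $\ip be\leq0$ and $\ip bg\leq0$. Then $\ip bf>0$, and we may assume $n=1$. We check that $b_e<b_f$, using \eqref{eq2.3.1}. If $n'=0$, then $2b_e\leq b_f$. If $n'=1$, then $2b_e\leq b_f+b_g$. For $n''\geq1$, combine this with $b_e+b_g<2b_f$. For $n''=0$, combine it with $2b_g\leq b_e$.
\end{proof}

\subsection{}\label{ss2.4}
We also need the preceding lemma after a change of frame.

\begin{cor*}
Let $\{e,u,f'\}$ be a frame with $k:=-\ip u{f'}\geq1$ and $l:=-\ip e{f'}\geq1$. Suppose that $u$, $f'$ and $e+lf'$ have positive height. Let $b$ be a root whose $u$-coordinate is positive, with $\ip b{f'}>0$ and $\ip be\leq0$. Then $h(b)\geq h(u)+kh(f')$.
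\end{cor*}

\begin{proof}
Apply Lemma \ref{ss2.3} to the frame obtained by reflection in $f'$, with $-f'$, $u+kf'$, $e+lf'$ in the roles of $e,f,g$. If $l=1$, the sum of the first and third of these roots is $e$, so the extra hypothesis of the lemma holds.
\end{proof}

\section{Root systems of rank three}\label{s3}

\subsection{The convexity theorem}\label{ss3.1}
This section is devoted to the following result. In types $A_3$ and $\widetilde A_2$, it follows from \cite[Theorem B]{BS2}.

\begin{thm*}
Let $\Phi$ have rank three, let $\g\in\Phi_+$, and let $H$ be a separable half of $X_\g$. If $\g\in\cone(H)$, then $\g$ is between two elements of $H$.
\end{thm*}

The proof occupies \ref{ss3.1}--\ref{ss3.9}. Call the elements of $X_\g$ \emph{low}. Fix a linear form $v_0$ which is positive on $H$, and assume for a contradiction that
\begin{equation}\label{eq3.1.1}
\text{$\g\in\cone(H)$, but $\g$ is not between two elements of $H$.}
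\end{equation}
By Carath\'eodory's theorem, $H$ spans $V$. Hence $\g\notin\Pi$, since a simple root does not occur in any root of smaller absolute height. Since $\g=s_x\g+\ip x\g x$, Lemma \ref{ss2.2}(b) and \eqref{eq3.1.1} give
\begin{equation}\label{eq3.1.2}
x\in H,\quad h(x)>0,\quad \ip x\g>0\quad\Longrightarrow\quad s_x\g\in-H.
\end{equation}

\subsection{Good frames}\label{ss3.2}
Call a frame \emph{good} if it contains $\g$ and each of its inversions $x$ satisfies $\ip x\g<0$.

\begin{lem*}
\leavevmode
\begin{enumerate}
\item Every inversion of a good frame is low.
\item There is a good frame $\D$ such that $\ip x\g\leq-2$ for every inversion $x$ of $\D$ which lies in $\D\cap -H$.
\end{enumerate}
\end{lem*}

\begin{proof}
Let $x$ be an inversion of a good frame. If $\ip x\g\leq-2$, then $x$ is low by Lemma \ref{ss2.2}(a). If $\ip x\g=-1$, then the root $x+\g$ is positive for the frame and has inner product $1$ with $\g$. It is therefore not an inversion, so $h(x)>-h(\g)$. This proves (a).

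Starting from $\Pi$, repeatedly reflect the frame in one of its elements having positive inner product with $\g$, until $\g$ belongs to the frame. The process stops by \ref{ss1.4}. Each inversion of the last frame is the negative of one of the reflecting roots, so that frame is good.

Choose a good frame $\D$ with as few inversions in $-H$ as possible. Suppose that $x\in\D\cap-H$ is an inversion with $\ip x\g=-1$. The frame $s_xs_\g\D$ contains $\g$ and $-(x+\g)$. Its inversions are those of $\D$, with $x$ replaced by $-(x+\g)$, so it is good. But $-(x+\g)\in H$, by \eqref{eq3.1.2} applied to $-x$. This contradicts the choice of $\D$.
\end{proof}

Fix $\D$ as in (b). Since $\g\notin\Pi$, we may write $\D=\{e_0,\g,g_0\}$ with $e_0$ an inversion, chosen in $-H$ if possible. We distinguish three cases.
\begin{itemize}
\item[(A)] $e_0\in-H$.
\item[(B)] $e_0\in H$, $\ip{e_0}\g\leq-2$, $\ip{g_0}\g=0$, $\ip{e_0}{g_0}=-1$, and $e_0+g_0$ is an inversion of $\D$ lying in $-H$.
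\item[(C)] Neither (A) nor (B) holds.
\end{itemize}
In cases (A) and (C), put $\D_0:=\D$ and $c:=e_0$. In case (B), put $\D_0:=s_{g_0}\D=\{e_0+g_0,\g,-g_0\}$ and $c:=e_0+g_0$. Let $R$ be the plane spanned by $c$ and $\g$. In cases (A) and (B), $c$ is an inversion lying in $-H$, and $\ip c\g\leq-2$.

We next choose a root $y\in R$ such that
\begin{equation}\label{eq3.2.1}
\text{$y\in-H$, and no low root is between $y$ and $\g$.}
\end{equation}
In case (C), take $y:=-e_0$. In cases (A) and (B), let $y$ be the low root in $\cone(c,\g)$ whose ray is nearest to that of $\g$. Then $h(y)>0$. For otherwise $y$ is an inversion of $\D$, and $s_y\g$ is a low root between $y$ and $\g$ by Lemma \ref{ss2.2}(b). Thus $y\neq c$, so $\g$ is between $-c\in H$ and $y$. Hence $y\in-H$ by \eqref{eq3.1.1}.

\subsection{A supporting plane}\label{ss3.3}
Since $v_0(y)<0$, there is a largest $t\geq0$ such that
\[
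m:=\g+ty\in\cone(H).
\]
The cone spanned by $H$ is pointed, polyhedral and three-dimensional. So there is a linear form $v$, non-negative on $H$, whose kernel $L$ meets this cone in a facet, with $v(m)=0$ and $v(y)<0$. The facet is spanned by two linearly independent elements of $H$. By \eqref{eq3.1.1} we have $t>0$. Therefore $v(\g)>0$, and $L\cap R$ is spanned by $m$. Note that a low root on which $v$ is positive lies in $H$.

The only possible inversion of $\D_0$ which is not an inversion of $\D$ is $-g_0$, in case (B). In that case $v(e_0)\geq0$, and $v(c)<0$ because $y\in\cone(c,\g)$. So $v(-g_0)=v(e_0)-v(c)>0$. It follows that, for every inversion $x$ of $\D_0$,
\begin{equation}\label{eq3.3.1}
v(x)\leq0\quad\Longrightarrow\quad\text{$x$ is low and $\ip x\g<0$}.
\end{equation}
Applying \eqref{eq3.1.2} to $-x$, we also get, for every inversion $x$ of $\D_0$,
\begin{equation}\label{eq3.3.2}
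v(x)<0\quad\Longrightarrow\quad v(s_x\g)\leq0.
\end{equation}

\subsection{Simple roots of the supporting plane}\label{ss3.4}
Let $a,b$ be the simple roots of the rank two system $\Phi\cap L$ with respect to the $\D_0$-positive roots. In the basis $\D_0$, the vector $m$ has positive $\g$-coordinate, and its coordinate at the element outside $R$ is zero. Since $a$ and $b$ do not both lie in $R$, we may label them so that
\[
m=\sigma b-\tau a,\qquad \sigma>0,\quad\tau\geq0.
\]
As $\ip ab\leq0$, we have $\ip bm>0$.

\begin{lem*}
One has $b\in H$ and $\ip b\g\leq0$. No root is proportional to $m$. In particular, $\tau>0$ and $a,b\notin R$.
\end{lem*}

\begin{proof}
Recall that $m\in\cone(H\cap L)$, so $v_0(m)>0$. Suppose that $v_0(a)>0$. Then $v_0(b)>0$, so $H\cap L\subseteq\cone(a,b)$. Hence $\tau=0$, and $b\in H$ because $b$ spans an extreme ray of $\cone(a,b)$.

Now suppose that $v_0(a)\leq0$. Then $v_0(b)>0$, since otherwise $H\cap L\subseteq-\cone(a,b)$, contrary to $\sigma>0$. So it suffices to show that $b$ is low. If $h(b)<0$, this follows from \eqref{eq3.3.1}. Assume $h(b)>0$. If $h(a)<0$, then \eqref{eq3.3.1} gives $-a\in H$ and $\ip{-a}\g>0$. Then $s_a\g\in-H$ by \eqref{eq3.1.2}, which is impossible since $v(s_a\g)=v(\g)>0$. So $h(a)>0$. Now $L$ contains a low root other than $\pm a$. That root is an integral combination of $a$ and $b$ with coefficients of one sign, so its absolute height is at least $h(b)$. Hence $b$ is low.

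Thus $b\in H$. If $\ip b\g>0$, then $h(b)>0$ by \eqref{eq3.3.1}, and \eqref{eq3.1.2} contradicts $v(s_b\g)=v(\g)>0$. Finally, a root which is a positive multiple of $m$ must equal $b$, because $\tau\geq 0$. Then $b$ is a low root between $y$ and $\g$, contrary to \eqref{eq3.2.1}.
\end{proof}

Since $b$ is low, we shall reach a contradiction by proving that
\begin{equation}\label{eq3.4.1}
h(b)\geq h(\g).
\end{equation}

\subsection{A second frame}\label{ss3.5}
The next lemma provides a frame adapted to $v$. We use the notation of \ref{ss2.3} for it.

\begin{lem*}
There is a frame $\D_1=\{e,f,g\}$, with $e,f\in R$ and with the same positive roots outside $R$ as $\D_0$, which has the following properties. In case \textup{(C)}, it is $\D$, with $(e,f,g)=(e_0,\g,g_0)$.
\begin{enumerate}
\item The vector $m$ is between $f$ and $-e$, and $v(e),v(f)>0$. Also $n\geq1$, $h(f)\geq h(\g)$ and $h(f)>\eta>0$.
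\item $b_f\geq1$, $b_g\geq1$, $v(g)<0$ and $\ip be<0$.
\item If $\ip b{e+g}>0$, then $v(e+g)<0$.
\item In cases \textup{(A)} and \textup{(B)}, $n\geq2$ and $\g=\lambda e+\mu f$ with $\lambda>\mu>0$. If moreover $\xi:=h(f+ne)$ is positive, then $\xi<\eta$ and $h(\g)=\eta+n\xi$.
\end{enumerate}
\end{lem*}

\begin{proof}
In case (C), part (a) is clear. Consider cases (A) and (B), and let $(x_i)$ be the sequence of $(c,\g)$. Put $\Gamma_0:=\D_0$ and $\Gamma_{i+1}:=s_{x_i}\Gamma_i$. Then $\Gamma_i$ contains $-x_{i-1}$ and $x_i$, and has the same positive roots outside $R$ as $\D_0$. In particular, $b$ is positive for each $\Gamma_i$. The sum of its coordinates cannot decrease forever, so $\ip b{x_j}\leq0$ for some $j\geq0$.

Since $\ip b\g\leq0<\ip bm$, we have $m\notin\cone(x_j,\g)$. As $m$ lies in $\cone(c,\g)$ and is not proportional to a root, it is between $x_{i-1}$ and $x_i$ for some $i\geq1$. Put
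\[
\D_1:=\Gamma_i,\qquad e:=-x_{i-1},\qquad f:=x_i.
\]
Then $n=-\ip c\g\geq2$, and $v(e),v(f)>0$ because $v(m)=0<v(\g)$. No root is between $x_{i-1}$ and $x_i$. So $x_i$ is between $y$ and $\g$, and $x_{i-1}$ either equals $y$ or is between $y$ and $\g$. Roots between $y$ and $\g$ are $\D$-positive and not low, so they are higher than $\g$ by Lemma \ref{ss3.2}(a). Since $h(y)>0$, we get $\eta>0$ and $h(f)>h(\g)$. Lemma \ref{ss2.2}(a) gives $h(f)>\eta$. This proves (a).

Let $(y_j)$ be the sequence of $(e,f)$. Then $y_j=-x_{i-1-j}$ for $0\leq j\leq i$, so $\g=y_i=p_{i+1}e+p_if$. Also $i\geq2$, since $h(x_0)<0<h(x_{i-1})$. If $\xi=h(y_1)>0$, the heights of the $y_j$ increase, and
\[
h(f)=n\eta+\xi,\qquad h(y_2)=\eta+n\xi,\qquad h(y_3)=n\eta+(n^2-1)\xi>h(f).
\]
As $h(\g)<h(f)$, this forces $i=2$ and $\xi<\eta$. This proves (d).

In all cases, $a$ and $b$ are $\D_1$-positive. Comparing coordinates in $m=\sigma b-\tau a$ gives
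\begin{equation}\label{eq3.5.1}
\sigma b_f-\tau a_f>0,\qquad \sigma b_g=\tau a_g.
\end{equation}
So $b_f\geq1$, and then $v(b)=0$ forces $b_g\geq1$ and $v(g)<0$. If $\ip be\geq0$, then $\ip bm>0$ gives $\ip bf>0$. In case (C) this contradicts $\ip b\g\leq0$. In the other cases it contradicts
\[
\ip b{e+f}=(2-n)(b_e+b_f)-(n'+n'')b_g\leq0.
\]
This proves (b).

For (c), let $z:=b_fa-a_fb\in L$. Then $z_f=0$ and $\ip bz\leq0$. By \eqref{eq3.5.1}, $z_g=\tau^{-1}b_g(\sigma b_f-\tau a_f)>0$. If $\ip bg>-\ip be>0$, the inequality $z_e\ip be+z_g\ip bg\leq0$ gives $z_e>z_g$. Then $v(z)=0$ gives $-v(g)>v(e)$.
\end{proof}

\subsection{The general case}\label{ss3.6}
If Lemma \ref{ss2.3} applies to $\D_1$ and $b$, then $h(b)\geq h(f)\geq h(\g)$, which is \eqref{eq3.4.1}. By Lemma \ref{ss3.5}, it applies unless $h(g)<0$ or
\begin{equation}\label{eq3.6.1}
n'=1,\qquad h(e+g)<0,\qquad \ip b{e+g}>0.
\end{equation}
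In case (C) we have $h(g)>0$. For otherwise $g$ is an inversion of $\D$ with $v(g)<0$, so it lies in $-H$, and we are in case (A). Further, $h(g)<0$ implies $n'\leq1$ by Lemma \ref{ss2.2}(a). Three exceptional situations remain, and we treat them in turn.

\subsection{The first exception}\label{ss3.7}
Assume \eqref{eq3.6.1}. Put
\[
u:=-(e+g),\qquad \theta:=h(u)>0,\qquad f':=s_gs_ef=f-nu+n''g.
\]
Then $\D_2:=s_gs_e\D_1=\{e,u,f'\}$ is a frame with
\[
\ip eu=-1,\qquad \ip u{f'}=-n,\qquad \ip e{f'}=-n''.
\]
Write $b=b_1e+b_2u+b_3f'$. Since $b_3=b_f\geq1$, the root $b$ is $\D_2$-positive. It has negative inner product with $e$ and with $u$, so $\ip b{f'}>0$. By Lemma \ref{ss3.5}(c), $v(u)>0$. The root $-u$ is an inversion of $\D_1$ outside $R$, and hence an inversion of $\D_0$. So \eqref{eq3.3.2} gives
\begin{equation}\label{eq3.7.1}
v(s_u\g)\leq0.
\end{equation}
We also record that $s_ue=e+u$, that
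\[
q:=s_uf=f-(n+n'')u=f'+n''e,
\]
and that $v(f')=-(b_1v(e)+b_2v(u))/b_3$.

\emph{Cases \textup{(A)} and \textup{(B)}.} Since $n\geq2$ and $\ip b{f'}>0$, we have $b_2<b_3$. Since $\ip be<0$, we have $2b_1<b_2+n''b_3<(1+n'')b_3$. By Lemma \ref{ss3.5}(d),
\[
v(s_u\g)=\Bigl(\lambda-\mu\frac{b_2}{b_3}\Bigr)v(u)+\Bigl(\lambda+\mu n''-\mu\frac{b_1}{b_3}\Bigr)v(e)>0.
\]
This contradicts \eqref{eq3.7.1}.

\emph{Case \textup{(C)}.} Here $f=\g$ and $h(g)>0$. If $b_2=0$, then $2b_1<n''b_3$ and $v(q)=(n''-b_1/b_3)v(e)>0$, contrary to \eqref{eq3.7.1}. So $b_2\geq1$.

Suppose that $n''=0$. If $n\geq2$, then we are in case (B), since $e+g$ is an inversion of $\D$ with $v(e+g)<0$. So $n=1$ and $\Phi$ has type $A_3$. Then $b$ is $u+f'$ or $e+u+f'$. These roots have inner product $1$ with $u$ and with $e$ respectively, a contradiction.

Suppose that $n=n''=1$, so that $\Phi$ has type $\widetilde A_2$. The form is positive semidefinite, with radical spanned by $\delta:=e+u+f'=\g-u$. We have $\ip b{f'}=-\ip be-\ip bu\geq2$, so $b-f'$ is in the radical. Thus $b=f'+j\delta$ with $j=b_2$. The root
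\[
x:=s_eb=b+e=(j+1)\g-(j+2)u
\]
has $v(x)=v(e)>0$, and $\g$ is between $x$ and $u\in H$. By \eqref{eq3.1.1}, $x$ is not low. It is $\D$-positive, so $h(x)\geq h(\g)$ by Lemma \ref{ss3.2}(a). Hence $h(b)=h(x)+\eta>h(\g)$.

Finally, suppose that $n''\geq1$ and $(n,n'')\neq(1,1)$. Note that
\begin{equation}\label{eq3.7.2}
h(f')=h(\g)-n\theta+n''h(g).
\end{equation}
If $n\geq2$, apply Lemma \ref{ss2.2}(a) to the $\D_2$-positive roots $-g=e+u$ and $q$, whose inner product is $-n$. This gives $h(q)>0$, so $h(\g)>(n+1)\theta$ and $h(f')>0$. If $n''\geq2$, the same lemma applied to $e$ and $f'$ gives $h(f')>\eta$. If $n''=1$, then $n\geq2$ and $e+f'=q$. So in every instance both $f'$ and $e+n''f'$ have positive height. Corollary \ref{ss2.4} and \eqref{eq3.7.2} now give
\[
h(b)\geq\theta+nh(f')>h(\g)+(n-1)\bigl(h(\g)-(n+1)\theta\bigr)\geq h(\g).
\]

\subsection{The second exception}\label{ss3.8}
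Assume that $h(g)<0$, that $n'=1$, and that \eqref{eq3.6.1} fails. We are in case (A) or (B), so $n\geq2$. Put $\theta:=-h(e+g)$. Then $\theta>\eta$, and $\ip b{e+g}\leq0$.

We claim that $n''=0$. The $\D_1$-positive roots $e+g=s_eg$ and $f+ne=s_ef$ have inner product $-n''$. If $n''\geq2$, Lemma \ref{ss2.2}(a) gives $\xi>\theta$. If $n''=1$, their sum is a root, of height $\xi-\theta$, whose inner product with $g$ is $-n$. The same lemma again gives $\xi>\theta$. In both cases $\xi>\eta$, contrary to Lemma \ref{ss3.5}(d). This proves the claim.

The root $b$ is positive for both $\D_1$ and $s_g\D_1=\{e+g,f,-g\}$. The second fact gives $b_e\geq b_g$. Using the first frame if $\ip bg\leq0$, and the second if $\ip bg>0$, we see that $\ip bf>0$. Hence $b_f>b_e$. Since $\ip{e+g}f=-n$, Lemma \ref{ss2.2}(a) gives $h(f)>\theta$. Therefore
\[
h(b)=b_fh(f)-(b_e-b_g)\eta-b_g\theta\geq(b_f-b_e)h(f)\geq h(f)\geq h(\g).
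\]

\subsection{The third exception}\label{ss3.9}
Assume that $h(g)<0$ and $n'=0$. Again we are in case (A) or (B), so $n\geq2$. The root $b$ involves both $f$ and $g$, so $g$ is not orthogonal to both $e$ and $f$. Thus $n''\geq1$. Put
\[
u:=-g,\qquad \theta:=h(u)>0,\qquad f':=s_gf=f+n''g.
\]
Then $\D_2:=s_g\D_1=\{e,u,f'\}$ is a frame with $\ip e{f'}=-n$ and $\ip u{f'}=-n''$. By Lemma \ref{ss2.2}(a), $h(f')>\eta$.

Suppose first that $\ip bg\leq0$, that is, $2b_g\leq n''b_f$. Then $\ip bf>0$, so $b_f>b_e$. If $b_f=1$, then $2b_g\leq n''$ and $n''b_g<2$, which is impossible as $b_g\geq1$. So $b_f\geq2$, and $r:=b_g/n''$ satisfies $b_f-r\geq1$. Since $b=b_ee+(b_f-r)f+rf'$, we obtain
\[
h(b)\geq h(f)+(b_f-1-b_e)\eta\geq h(f)\geq h(\g).
\]

Now suppose that $\ip bg>0$. Write $b=b_1e+b_2u+b_3f'$, with non-negative coefficients. Since $\ip be<0$ and $\ip bu<0$, we have $\ip b{f'}>0$, and so $b_3>b_1$. If $b_2=0$, then $v(f')=-(b_1/b_3)v(e)$, and
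\[
v(s_g\g)=\lambda v(e)+\mu v(f')>0.
\]
This contradicts \eqref{eq3.3.2}, since $g$ is an inversion of $\D_0$ with $v(g)<0$. So $b_2\geq1$, and Corollary \ref{ss2.4} gives
\[
h(b)\geq\theta+n''h(f').
\]
If $n''=1$, the right side is $h(f)$. If $n''\geq2$, Lemma \ref{ss2.2}(a) applied to $g$ and $f+ne$ gives $\xi>(n''-1)\theta$. Hence $(2n''-1)\theta<3\xi$, and Lemma \ref{ss3.5}(d) gives $\xi<\eta$ and $h(\g)=\eta+n\xi$. As $h(f')=n\eta+\xi-n''\theta$, we conclude that
\[
h(b)\geq\theta+2h(f')>2n\eta-\xi>\eta+n\xi=h(\g).
\]

In every situation we have obtained either a contradiction or \eqref{eq3.4.1}, which is itself a contradiction. This completes the proof of Theorem \ref{ss3.1}.\qed

\section{Closures of coclosed sets}\label{s4}

\subsection{Separability}\label{ss4.1}
Applied to subsystems, the next corollary says that the ordering of $\Phi_+$ by height is suitable in the sense of \cite{BS2}.

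\begin{cor*}
If $\Phi$ has rank three and $t\in\mathbb R$, then every coherent half of $\{x\in\Phi\mid|h(x)|<t\}$ is separable.
\end{cor*}

\begin{proof}
We use induction on the size of the set, the empty case being trivial. Let $H'$ be a coherent half of $X_\g\cup\{\pm\g\}$. Replacing $H'$ by $-H'$ if necessary, assume that $-\g\in H'$. By induction, $H:=H'\cap X_\g$ is separable. If $H'$ is not separable, then $0$ is a non-trivial non-negative combination of its elements. This combination must involve $-\g$, so $\g\in\cone(H)$. By Theorem \ref{ss3.1}, $\g$ is between two elements of $H$, contrary to the coherence of $H'$.
\end{proof}

\subsection{Forced roots}\label{ss4.2}
Now let $\Phi$ have any finite rank. Say that a coherent half $H$ of $X_\g$ \emph{forces} a root if that root is between two elements of $H$. Thus $H\cup\{\g\}$ is coherent if and only if $H$ does not force $-\g$, and $H\cup\{-\g\}$ is coherent if and only if $H$ does not force $\g$.

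\begin{prop*}
Let $\g\in\Phi_+$ and let $H$ be a coherent half of $X_\g$.
\begin{enumerate}
\item $H$ does not force both $\g$ and $-\g$.
\item If $H$ forces $\g$, then $\g$ is between two positive roots in $H$. If $H$ forces $-\g$, then $\g$ is between two positive roots in $-H$.
\end{enumerate}
\end{prop*}

\begin{proof}
Suppose that $\g$ is between $x,y\in H$ and that $-\g$ is between $x',y'\in H$. Let $P$ and $P'$ be the planes spanned by these two pairs. If $P=P'$, then by Carath\'eodory's theorem $0$ is a positive combination of at most three of the four roots, contrary to coherence. If $P\neq P'$, choose frames $\{\g,\beta\}$ of $\Phi\cap P$ and $\{\g,\beta'\}$ of $\Phi\cap P'$. The roots $\g,\beta,\beta'$ are linearly independent. By \ref{ss1.3} they generate a subsystem $\Psi$ of rank three, and $\Psi$ contains $x,y,x',y'$. By Corollary \ref{ss4.1}, some linear form is positive on $H\cap\Psi$. It is then positive on both $\g$ and $-\g$, which is absurd. This proves (a).

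For (b), let $\g$ be between $x,y\in H$. We may assume that $x$ is positive and $y$ is negative. Then $x$ is between $\g$ and $-y$, so $x$ is not a simple root of the rank two system containing these roots. Both simple roots of that system are therefore lower than $x$. Let $\beta$ be the one on the same side of $x$ as $\g$. Then $\beta\in X_\g$, the root $\g$ is between $x$ and $\beta$, and $x$ is between $-y$ and $\beta$. Coherence gives $\beta\in H$, as required. The second assertion follows on replacing $H$ by $-H$.
\end{proof}

\subsection{Extension of biclosed sets}\label{ss4.3}
List the positive roots as $\g_1,\g_2,\ldots$ in order of increasing height, and put $Y_k:=\{\g_1,\ldots,\g_k\}$ for $k\geq0$.

\begin{prop*}
Let $U\subseteq\Phi_+$ be coclosed, and let $B_k$ be biclosed in $Y_k$, with $U\cap Y_k\subseteq B_k$. Then $\ol{U\cup B_k}$ is biclosed, and its intersection with $Y_k$ is $B_k$.
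\end{prop*}

\begin{proof}
For $i>k$, put $B_i:=B_{i-1}\cup\{\g_i\}$ if $\g_i$ lies in $U$ or is between two elements of $B_{i-1}$. Otherwise put $B_i:=B_{i-1}$. We show by induction that $B_i$ is biclosed in $Y_i$. Let $H$ be the coherent half of $X_{\g_i}$ whose positive roots are the elements of $B_{i-1}$.

If $\g_i\notin B_i$, then $H$ does not force $\g_i$, by Proposition \ref{ss4.2}(b). If $\g_i$ is between two elements of $B_{i-1}$, then $H$ does not force $-\g_i$, by Proposition \ref{ss4.2}(a). If $\g_i\in U$, then again $H$ does not force $-\g_i$. For otherwise $\g_i$ is between two elements of $Y_{i-1}\setminus B_{i-1}$, and these lie outside the coclosed set $U$. In each case $B_i$ is biclosed in $Y_i$.

So $B:=\bigcup_iB_i$ is biclosed, and $B\cap Y_k=B_k$. By construction, $U\cup B_k\subseteq B\subseteq\ol{U\cup B_k}$. Since $B$ is closed, it equals $\ol{U\cup B_k}$.
\end{proof}

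\subsection{}\label{ss4.4}
Taking $k=0$ in the proposition and its proof gives the following description of closures.

\begin{cor*}
In finite rank, the closure of a coclosed set $U$ is biclosed. A positive root lies in $\ol U$ if and only if it lies in $U$ or is between two elements of $\ol U$ of smaller height.
\end{cor*}

\subsection{Arbitrary rank}\label{ss4.5}
We now drop the assumption that $S$ is finite, and prove part (a) of the main theorem.

\begin{thm*}
The closure of any coclosed subset of $\Phi_+$ is biclosed.
\end{thm*}

\begin{proof}
For $J\subseteq S$, let $\Phi_J$ be the standard parabolic subsystem, consisting of the roots in the span of the $\alpha_s$ with $s\in J$. If a root of $\Phi_J$ is between two positive roots, then both lie in $\Phi_J$. Hence, for $A\subseteq\Phi_+$, the set $\ol{A\cap\Phi_J}\cup(\Phi_+\setminus\Phi_J)$ is closed, and
\begin{equation}\label{eq4.5.1}
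\ol A\cap\Phi_J=\ol{A\cap\Phi_J}.
\end{equation}
Let $U$ be coclosed. For finite $J$, Corollary \ref{ss4.4} and \eqref{eq4.5.1} show that $\ol U\cap\Phi_J$ is biclosed in $\Phi_J\cap\Phi_+$. Any three roots lie in some such $\Phi_J$, so $\ol U$ is biclosed.
\end{proof}

\section{The completion of weak order}\label{s5}

\subsection{The ortholattice of biclosed sets}\label{ss5.1}
For $B\in\CB$, write $B^{\complement}:=\Phi_+\setminus B$. The next result is part (b) of the main theorem.

\begin{thm*}
\leavevmode
\begin{enumerate}
\item $\CB$ is a complete ortholattice with orthocomplement $B\mapsto B^{\complement}$, and $\bigvee_iB_i=\ol{\bigcup_iB_i}$ for every family $(B_i)$ in $\CB$.
\item If $C\in\CB$ is disjoint from every $B_i$, then it is disjoint from $\bigvee_iB_i$.
\item The map $w\mapsto\Phi_w$ is an isomorphism of the weak order onto an order ideal of $\CB$. It preserves meets of non-empty families and all joins which exist in $W$.
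\end{enumerate}
\end{thm*}

\begin{proof}
The union of the $B_i$ is coclosed, so its closure is biclosed by Theorem \ref{ss4.5}. That closure is contained in every biclosed set containing all the $B_i$, so it is their join. Complementation is an order reversing involution of $\CB$, so meets exist as well. Clearly $B\vee B^{\complement}=\Phi_+$ and $B\wedge B^{\complement}=\emptyset$. This proves (a). In (b), $C^{\complement}$ is an upper bound of the $B_i$.

The sets $\Phi_w$ are exactly the finite biclosed sets \cite[Lemma 4.1(iv)]{DyWeak}, so they form an order ideal. This ideal contains the meet in $\CB$ of each of its non-empty families, and the join in $\CB$ of each family which is bounded in it. This proves (c).
\end{proof}

\subsection{Covering relations}\label{ss5.2}
The following lemma shows that a covering relation in $\CB$ adds a single root.

\begin{lem*}
If $B\subseteq C$ in $\CB$ and $|C\setminus B|\geq2$, then there is $D\in\CB$ with $B\subsetneq D\subsetneq C$.
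\end{lem*}

\begin{proof}
First let $S$ be finite. Let $\g_j$ and $\g_k$, with $j<k$, be the two lowest roots of $C\setminus B$, and let $P$ be the plane they span. The set $Y_k\cap P$ is linearly ordered by slope, and its biclosed subsets are its initial and final segments. Two nested segments of this kind which differ by two elements have a third strictly between them. So we may adjoin one of $\g_j,\g_k$ to $B\cap Y_k$ to obtain a set $D_k$ such that $D_k\cap P$ is biclosed in $Y_k\cap P$.

On any triple in $Y_k$ which does not contain both $\g_j$ and $\g_k$, the set $D_k$ agrees with $B$ or with $C$. Hence $D_k$ is biclosed in $Y_k$. By Proposition \ref{ss4.3}, we may take $D:=\ol{B\cup D_k}$.

In general, choose a finite $J\subseteq S$ such that $\Phi_J$ contains two roots of $C\setminus B$. There is a set $D'$, biclosed in $\Phi_J\cap\Phi_+$, lying strictly between $B\cap\Phi_J$ and $C\cap\Phi_J$. It is coclosed in $\Phi_+$, so $D:=\ol{B\cup D'}$ is biclosed. We have $B\subseteq D\subseteq C$, and $D\cap\Phi_J=D'$ by \eqref{eq4.5.1}.
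\end{proof}

\subsection{Reflection orders}\label{ss5.3}
A \emph{reflection order} is a total order of $\Phi_+$ all of whose initial sections are biclosed. We conclude with part (c) of the main theorem.

\begin{thm*}
Every maximal chain of $\CB$ is the set of initial sections of a unique reflection order. Every biclosed set is an initial section of a reflection order.
\end{thm*}

\begin{proof}
Let $\mathscr C$ be a maximal chain. The union and the intersection of any subfamily of $\mathscr C$ are biclosed and comparable with all members of $\mathscr C$, so they belong to $\mathscr C$. For $\alpha\in\Phi_+$, let $B_\alpha^-$ be the largest member not containing $\alpha$, and let $B_\alpha^+$ be the smallest member containing it. By maximality and Lemma \ref{ss5.2}, $B_\alpha^+=B_\alpha^-\cup\{\alpha\}$.

Thus the relation $\alpha\preceq\beta$ defined by $B_\alpha^+\subseteq B_\beta^+$ is a total order. Each member of $\mathscr C$ is an initial section of it. Conversely, an initial section is the union of the sets $B_\alpha^+$ for its elements $\alpha$, so it belongs to $\mathscr C$. A total order is determined by its initial sections, which gives uniqueness. Finally, every element of $\CB$ lies in a maximal chain.
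\end{proof}

\begin{rem*}
(1) The restriction on the Coxeter matrix enters through the integrality of a symmetric form. It is used throughout Sections \ref{s2} and \ref{s3}, for instance to know that two non-orthogonal simple roots have inner product $-1$ or at most $-2$. We make no claim about Theorem \ref{ss3.1} for other labels.

(2) In \cite[Section 10]{DyGrp2}, a protorootoid is attached to the initial sections of reflection orders, and it is conjectured to be a complete rootoid. That statement concerns one weak order for each object of the underlying groupoid. Only the inclusion order on $\CB$ has been treated here.
\end{rem*}

\end{document}
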